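\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\title{Simple eigenvalues and Poisson statistics\\ for the random displacement model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalues of random Schr\"odinger operators on $\R^d$ that are not monotone in their random parameters. Two models are considered. The first is the random displacement model in dimension $d\geq2$, for which Klopp, Loss, Nakamura and Stolz proved localization near the bottom of the spectrum. Under their hypotheses, we show that near the bottom of the spectrum the eigenvalues are almost surely simple, the density of states is absolutely continuous, and the local eigenvalue process at almost every energy converges to a Poisson process. The second is the alloy-type model with a single-site potential of arbitrary sign. There we obtain simplicity near the bottom of the spectrum, and the other two conclusions as soon as localization holds. The proofs require no Minami estimate.
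\end{abstract}

\section{Introduction}

Two classical theorems describe the eigenvalues of the Anderson model on $\Z^d$ in its localized regime. The first, due to Simon \cite{Si94}, says that they are almost surely simple. The second, due to Minami \cite{Mi} after the one-dimensional work of Molchanov \cite{Mo}, concerns their fluctuations. If $E_1\leq E_2\leq\cdots$ are the eigenvalues of the restriction $H_L$ of the operator to a cube of side $L$, then
\begin{equation}\label{xi}
\xi_{L,E}=\sum_i\delta_{L^d(E_i-E)}
\end{equation}
converges in distribution to a Poisson process, whose intensity is the density of states at $E$. The main step is Minami's estimate, valid for every interval $J$:
\begin{equation}\label{minami}
\Pb\big(\tr\one_J(H_L)\geq2\big)\leq C\big(L^d|J|\big)^2 .
\end{equation}
It also gives another proof of simplicity \cite{KM}.

Both theorems use the fact that each random variable multiplies a non-negative operator of rank one. Poisson statistics is nevertheless expected to accompany localization in general; this is one half of the spectral statistics conjecture (see \cite{AW,DE}). In dimension one, Klopp \cite{K14} derived estimates of type \eqref{minami} from localization and a Wegner estimate, and Han \cite{Han} recently treated Bernoulli potentials. In higher dimension, there are results for point interactions \cite{HKK} and for discrete alloy models that reduce to rank one \cite{TV}, and a level spacing bound for a non-monotone lattice model \cite{IM}. For bounded potentials on $\R^d$ with $d\geq2$, the strongest result we know is that of Dietlein and Elgart \cite{DE}. They prove simplicity and Poisson statistics near the bottom of the spectrum for alloy-type potentials $\sum_y\omega_yu(x-y)$ with $u\geq0$, under a covering condition. Such an operator is an increasing function of each $\omega_y$.

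Here we are interested in the \emph{random displacement model}
\begin{equation}\label{rdm}
H_\omega=-\Delta+\sum_{y\in\Z^d}q(x-y-\omega_y),
\end{equation}
which describes an electron in a crystal whose atoms have been moved independently from their lattice positions. Changing one displacement $\omega_y$ is a perturbation of infinite rank and of no definite sign. Localization was first obtained in a semiclassical regime \cite{K93} and for small displacements in a periodic background \cite{GhK}. Klopp, Loss, Nakamura and Stolz \cite{KLNS} then proved it near the bottom of the spectrum with no small parameter, together with H\"older continuity of the integrated density of states. To our knowledge, simplicity of the eigenvalues and their local statistics have remained open for $d\geq2$. We settle both questions near the bottom of the spectrum, under exactly the hypotheses of \cite{KLNS} (Theorem \ref{main}). We also show that the density of states is absolutely continuous there.

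Our method is based on the \emph{forces} of an eigenfunction, that is, the expectations in this state of the derivatives $\partial H_\omega/\partial\omega_y$. We work in infinite volume. The spectrum is then dense pure point and perturbation theory is not available, but an exact identity relating eigenfunctions of two different operators is enough. It has two consequences. First, where a force is non-zero, the corresponding parameter is a Lipschitz function of the eigenvalue, and this gives absolute continuity. Second, almost surely all normalized eigenfunctions of a given eigenvalue have the same forces. At low energy, a two-dimensional eigenspace contains, for each cell, a function which nearly vanishes on that cell. A multiple eigenvalue therefore has small forces, which is impossible for \eqref{rdm}. This argument for simplicity is a non-monotone, infinite-volume version of the mechanism that Dietlein and Elgart \cite{DE} use for isolated clusters in finite volume. Finally, simplicity and Lebesgue's differentiation theorem take the place of \eqref{minami}.

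Section \ref{s2} fixes the framework and Section \ref{s3} presents the two models. The general results are stated in Section \ref{s4} and applied to the models in Section \ref{s5}. Section \ref{s6} deals with small displacements without symmetry. The proofs are gathered in Section \ref{s7}.

\section{Notations, assumptions and tools}\label{s2}

\subsection{Random operators}

We write $|\cdot|$ for the maximum norm of a vector and for the Lebesgue measure of a set. Let $\Lambda_L(z)=\{x\in\R^d:|x-z|<L/2\}$ and $\Lambda_L=\Lambda_L(0)$. For $y\in\Z^d$, let $\chi_y$ be the indicator function of $\Lambda_1(y)$. For an interval $J$, we set $J^\varepsilon=J+[-\varepsilon,\varepsilon]$. The notation $O(s^{-\infty})$ means $O(s^{-m})$ for every $m$.

The following data are fixed throughout:
\begin{itemize}
\item a bounded, real, $\Z^d$-periodic function $V_0$;
\item a compact convex set $K\subset\R^k$ with non-empty interior, and an absolutely continuous probability measure $\nu$ on $K$;
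\item a $C^1$ map $w:K\to L^\infty(\R^d;\R)$ and an odd integer $R$ such that every $w(a)$ vanishes almost everywhere outside $\Lambda_R$.
\end{itemize}
On $\Omega=K^{\Z^d}$, equipped with $\Pb=\nu^{\otimes\Z^d}$, we consider
\begin{equation}\label{H}
H_\omega=-\Delta+V_\omega,\qquad V_\omega(x)=V_0(x)+\sum_{y\in\Z^d}w(\omega_y)(x-y).
\end{equation}
The potentials $V_\omega$ are uniformly bounded. The spectrum of $H_\omega$ is almost surely a fixed set $\Sigma$, and it is contained in $\Sigma$ for every $\omega$ in the support of $\Pb$ (see \cite{St}). We put $E_0=\min\Sigma$. The density of states measure
\[
N(B)=\E\,\tr\big(\chi_0\one_B(H_\omega)\chi_0\big)
\]
has support $\Sigma$.

For $L$ odd and $z\in\Z^d$, let $\tilde\omega$ be the $L$-periodic extension of $(\omega_y)_{y\in\Lambda_L(z)}$. We denote by $H_L(z)$ the operator $-\Delta+V_{\tilde\omega}$ on $\Lambda_L(z)$ with periodic boundary conditions. Note that $V_{\tilde\omega}=V_\omega$ on $\Lambda_{L-2R}(z)$, and that disjoint cubes give independent operators. The process $\xi_{L,E}$ is defined by \eqref{xi} from the eigenvalues of $H_L=H_L(0)$, counted with multiplicity. Limits in $L$ are taken along odd integers.

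\subsection{Forces and assumptions}

Since $H_\omega$ is real, we only consider real eigenfunctions, and we normalize them in $L^2$. The \emph{force} of an eigenfunction $\psi$ at $y\in\Z^d$ is the vector
\begin{equation}\label{force}
f_y(\psi)=\int_{\R^d}(\nabla_aw)(\omega_y)(x-y)\,\psi(x)^2\,dx\in\R^k .
\end{equation}
For an isolated simple eigenvalue, it would be the gradient of the eigenvalue with respect to $\omega_y$. Let $I$ be a bounded open interval. We shall refer to the following properties.
\begin{itemize}
\item[(L)] Localization: almost surely the spectrum of $H_\omega$ in $I$ is pure point, and $\E\,Q_y=O(|y|^{-\infty})$, where
\[
Q_y=\sup\big\{\|\chi_0\,g(H_\omega)\one_I(H_\omega)\chi_y\|: g\text{ Borel},\ |g|\leq1\big\}.
\]
\item[(S)] Simplicity: almost surely, every eigenvalue in $I$ is simple.
\item[(F)] Non-zero force: almost surely, every eigenfunction with eigenvalue in $I$ satisfies $f_y(\psi)\neq0$ for some $y$.
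\end{itemize}
Property (L) is the usual output of multiscale analysis \cite{GK01}. We will deduce (S) and (F) from a single condition at the bottom of the spectrum.
\begin{itemize}
\item[(P)] Positive total force: there are $\kappa,\delta_0>0$ such that, almost surely, every eigenfunction with eigenvalue at most $E_0+\delta_0$ satisfies $\sum_y|f_y(\psi)|\geq\kappa$.
\end{itemize}
Under (S), an eigenvalue $\lambda\in I$ has an eigenfunction $\psi_\lambda$ which is unique up to sign. Its \emph{center} $x_\lambda\in\Z^d$ is the lexicographically first maximizer of $y\mapsto\|\chi_y\psi_\lambda\|$. Eigenvalues and eigenfunctions can be enumerated measurably \cite{GoK}, so the sums over eigenvalues used below are random variables.

\subsection{Classical tools}

Let $H=-\Delta+V$ with $V$ real and bounded, and let $E$ range over a bounded interval. The constants in (T1)--(T4) depend on $V$ only through a bound on $\|V\|_\infty$. For (T1)--(T3), see \cite[Sections B.9, C.1, C.2, C.8]{Si82}. Statement (T4) is from \cite{GK03}.
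\begin{itemize}
\item[(T1)] We have $\tr(\chi_y\one_{(-\infty,E]}(H)\chi_y)\leq C$. On a torus of side $L\geq1$, there are at most $CL^d$ eigenvalues below $E$, by the min-max principle.
\item[(T2)] If $H\psi=E\psi$, then $\|\nabla\psi\|_{L^2(U)}\leq C\|\psi\|_{L^2(U')}$, where $U'$ is the $1$-neighborhood of $U$.
\item[(T3)] If $H\geq E$, there is a positive $C^1$ weak solution $h$ of $Hh=Eh$ on $\R^d$. Any such solution satisfies Harnack's inequality $\sup_{\Lambda_R(y)}h\leq C_H\inf_{\Lambda_R(y)}h$, and
\begin{equation}\label{gs}
\int h^2\,\|\nabla(\psi/h)\|_{\R^d}^2\leq\langle\psi,(H-E)\psi\rangle,\qquad\psi\in H^2(\R^d).
\end{equation}
Here $\|\cdot\|_{\R^d}$ is the Euclidean norm. For $\psi\in C_c^\infty$, \eqref{gs} is an equality obtained by integration by parts; the general case follows by approximation.
\item[(T4)] If $g\in C^\infty(\R)$ and $|g^{(j)}(t)|\leq c_j(1+|t|)^{-1-j}$ for all $j\geq0$, then $\|\chi_0g(H)\chi_y\|=O(|y|^{-\infty})$. The constants depend on $g$ only through $(c_j)$.
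\end{itemize}
We also need the law of small numbers for point processes (see \cite[Section 11.2]{DVJ}).
\begin{itemize}
\item[(T5)] For each $L$, let $\eta_1,\dots,\eta_{b_L}$ be i.i.d.\ point processes on $\R$, with $b_L\to\infty$. Let $u_1,\dots,u_{b_L}$ be deterministic points that become equidistributed in $\Lambda_1$. Assume that, for every compact interval $A$,
\[
b_L\Pb(\eta_1(A)\geq1)\to c|A|,\qquad b_L\Pb(\eta_1(A)\geq2)\to0 .
\]
Then $\sum_j\eta_j\otimes\delta_{u_j}$ converges in distribution to the Poisson process on $\R\times\overline{\Lambda_1}$ with intensity $c\,dt\,dx$.
\end{itemize}

\section{Two models without monotonicity}\label{s3}

\subsection{The random displacement model}

This is the operator \eqref{rdm}, that is, $V_0=0$, $k=d$ and $w(a)=q(\cdot-a)$. We take $d\geq2$ and adopt the hypotheses of \cite{KLNS}.
\begin{itemize}
\item[(D1)] The function $q$ is real, $C^\infty$, even in each coordinate, and supported in $[-r,r]^d$ with $r<1/4$.
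\item[(D2)] The set $K$ is the cube $[r-\frac12,\frac12-r]^d$. The measure $\nu$ has a density in $C^1(K)$, and its support contains the corners of $K$.
\item[(D3)] The lowest eigenvalue $e(a)$ of $-\Delta+q(\cdot-a)$ on $\Lambda_1$, with Neumann boundary conditions, does not vanish identically on $K$.
\end{itemize}
We may take $R=1$. Condition (D3) holds, for instance, whenever $q\not\equiv0$ has a constant sign. We use the following known facts.

\begin{prop}[\cite{BLS}; \cite{KLNS}, Theorem 1.2 and Section 2]\label{known}
Assume (D1)--(D3).
\begin{enumerate}
\item The minimum of $e$ on $K$ is $E_0$. It is attained only at the corners of $K$, and $\nabla e\neq0$ at these points.
\item There is $\delta_1>0$ such that the spectrum of $H_\omega$ in $I_1=[E_0,E_0+\delta_1]$ is almost surely pure point and, for every $\zeta<1$,
\[
\E\sup_{|g|\leq1}\|\chi_xg(H_\omega)\one_{I_1}(H_\omega)\chi_y\|_2^2\leq C_\zeta\,e^{-|x-y|^\zeta},\qquad x,y\in\Z^d.
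\]
\end{enumerate}
\end{prop}
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm. In particular, (L) holds on $(E_0-\delta,E_0+\delta)$ for every $\delta\leq\delta_1$.

\subsection{The alloy-type model without sign condition}

Now $k=1$ and $w(a)=au$, so that
\begin{equation}\label{alloy}
H_\omega=-\Delta+V_0+\sum_{y\in\Z^d}\omega_y\,u(x-y).
\end{equation}
The function $u\in L^\infty(\R^d;\R)$ is non-zero and compactly supported, and $K=[a_-,a_+]$ is the convex hull of the support of $\nu$. We make no assumption on the sign, the mean or the symmetries of $u$. Localization near $E_0$ has been studied for several classes of sign-changing $u$; see \cite{K95,K02,KNa}. We keep (L) as a hypothesis for this model.

\section{From forces to local statistics}\label{s4}

\subsection{Absolute continuity and simplicity}

The first two theorems hold for every operator \eqref{H} and do not assume localization.

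\begin{thm}\label{rigid}\
\begin{enumerate}
\item Almost surely, any two eigenfunctions with the same eigenvalue have the same forces.
\item Let $B\subset\R$ be a Borel set with $|B|=0$. Almost surely, all the forces of every eigenfunction with eigenvalue in $B$ vanish.
\end{enumerate}
\end{thm}

Under (F), the second statement says that a null set $B\subset I$ almost surely contains no eigenvalue. If the spectrum in $I$ is pure point, then $\one_B(H_\omega)=0$ almost surely. This proves the next result.

\begin{cor}\label{ac}
Under (L) and (F), the measure $N$ is absolutely continuous on $I$.
\end{cor}
We then write $n(E)$ for its density.

\begin{thm}\label{small}
There is a constant $C_*>0$ such that, almost surely, every eigenfunction $\psi$ of a multiple eigenvalue $\lambda$ satisfies
\[
\sum_{y\in\Z^d}|f_y(\psi)|\leq C_*(\lambda-E_0).
\]
\end{thm}

Comparing this bound with (P), we get:

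\begin{cor}\label{simple}
Assume (P) and let $\delta=\min(\delta_0,\kappa/C_*)$. Then (S) and (F) hold on $(E_0-\delta,E_0+\delta)$.
\end{cor}

\subsection{Poisson statistics}

Besides $\xi_{L,E}$, we consider the eigenvalues of the infinite-volume operator together with their centers, in the spirit of \cite{KN}:
\[
\Xi_{L,E}=\sum_{\lambda\in I,\ x_\lambda\in\Lambda_L}\delta_{(L^d(\lambda-E),\ x_\lambda/L)} .
\]

\begin{thm}\label{poisson}
Assume (L), (S) and (F) on $I$. For Lebesgue almost every $E\in I$, the following limits hold in distribution as $L\to\infty$.
\begin{enumerate}
\item $\xi_{L,E}$ converges to the Poisson process on $\R$ with intensity $n(E)\,dt$.
\item $\Xi_{L,E}$ converges to the Poisson process on $\R\times\overline{\Lambda_1}$ with intensity $n(E)\,dt\,dx$.
\end{enumerate}
\end{thm}

By Corollary \ref{ac}, these limits hold, and have positive intensity, for $N$-almost every $E\in I$. We can also compute the distribution of the spacings in a fixed energy interval.

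\begin{cor}\label{spacing}
Under the same assumptions, let $I_0\subset I$ be a compact interval and let $E_1\leq E_2\leq\cdots$ be the eigenvalues of $H_L$. For every $t>0$, in probability,
\begin{equation}\label{sp}
\frac1{L^d}\#\big\{i:E_i,E_{i+1}\in I_0,\ L^d(E_{i+1}-E_i)>t\big\}\longrightarrow\int_{I_0}n(E)\,e^{-tn(E)}\,dE .
\end{equation}
\end{cor}

\section{Poisson statistics for the two models}\label{s5}

\subsection{Random displacement case}

\begin{prop}\label{Prdm}
Under (D1)--(D3), the operator \eqref{rdm} satisfies (P).
\end{prop}

This is a form of the positivity behind the Wegner estimate of \cite{KLNS}; we give a short proof from Proposition \ref{known}. Together with the localization statement in that proposition and the results of Section \ref{s4}, it yields our main theorem.

\begin{thm}\label{main}
Let $d\geq2$ and assume (D1)--(D3). There is $\delta>0$ such that the random displacement model has the following properties.
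\begin{enumerate}
\item Almost surely, all its eigenvalues in $[E_0,E_0+\delta)$ are simple.
\item The measure $N$ has a density $n$ on $[E_0,E_0+\delta)$.
\item For almost every $E\in(E_0,E_0+\delta)$, the processes $\xi_{L,E}$ and $\Xi_{L,E}$ converge in distribution to Poisson processes with intensities $n(E)\,dt$ and $n(E)\,dt\,dx$.
\item The spacing law \eqref{sp} holds for every compact interval $I_0\subset[E_0,E_0+\delta)$.
\end{enumerate}
\end{thm}

Since $E_0$ lies in the support of $N$, the set $\{n>0\}$ has positive measure in every neighborhood of $E_0$.

\subsection{Alloy case}

\begin{prop}\label{Palloy}
Every operator \eqref{alloy} satisfies (P).
\end{prop}

Section \ref{s4} therefore applies again.

\begin{thm}\label{mainalloy}
For every operator \eqref{alloy}, there is $\delta>0$ such that almost surely all eigenvalues in $[E_0,E_0+\delta)$ are simple. On every open interval $I\subset(E_0-\delta,E_0+\delta)$ where (L) holds, $N$ is absolutely continuous and the conclusions of Theorem \ref{poisson} and Corollary \ref{spacing} are valid.
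\end{thm}

\begin{rem}\rm
Compared with the Poisson theorem of \cite{DE}, Theorem \ref{mainalloy} needs no sign condition, no covering condition and no regularity of the density of $\nu$. On the other hand, \cite{DE} contains quantitative spacing bounds and treats every low energy at which the integrated density of states has a positive derivative. Our method gives no rate and does not identify the exceptional energies. For both models, it leaves simplicity open above $E_0+\delta$.
\end{rem}

\section{Extension to displacements without symmetry}\label{s6}

We turn to the regime of small displacements, in which Ghribi and Klopp \cite{GhK} established localization under suitable conditions on $q$ and $\nu$. Let $q\in C^1_c(\R^d;\R)$, let $V_0$, $K\subset\R^d$ and $\nu$ be as in Section \ref{s2}, and set $w(a)=q(\cdot-\varepsilon a)$. The supports of the single-site potentials may now overlap. Let $\varphi>0$ be the periodic ground state of $-\Delta+V_0+\sum_yq(\cdot-y)$.

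\begin{thm}\label{weak}
Assume that $\int\varphi^2\nabla q\neq0$. Then (P) holds for all small enough $\varepsilon>0$. Consequently, the conclusions of Theorem \ref{mainalloy} hold for this model.
\end{thm}

\section{Proofs}\label{s7}

\subsection{Proofs of Section \ref{s4}}

\subsubsection{Proof of Theorem \ref{rigid}}

We start with a deterministic lemma.

\begin{lem}\label{onepar}
Let $A_0$ be self-adjoint on a separable real Hilbert space, and let $t\mapsto W(t)$ be a $C^1$ map from an interval to the bounded self-adjoint operators. Set $A(t)=A_0+W(t)$. For a unit eigenvector $\psi$ of $A(t)$, set $f(t,\psi)=\langle\psi,W'(t)\psi\rangle$.
\begin{enumerate}
\item For all but countably many $t$, the function $f(t,\cdot)$ is constant on the unit sphere of each eigenspace of $A(t)$.
\item Let $|B|=0$. For almost every $t$, we have $f(t,\psi)=0$ for every unit eigenvector $\psi$ with eigenvalue in $B$.
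\end{enumerate}
\end{lem}

\proof If $A(t)\psi=\lambda\psi$ and $A(\tilde t)\tilde\psi=\tilde\lambda\tilde\psi$, self-adjointness gives
\begin{equation}\label{two}
(\tilde\lambda-\lambda)\langle\tilde\psi,\psi\rangle=\big\langle\tilde\psi,(W(\tilde t)-W(t))\psi\big\rangle .
\end{equation}

1. Let $\mathcal S$ be the set of triples $(t,\psi_1,\psi_2)$ such that $\psi_1,\psi_2$ are unit eigenvectors of $A(t)$ with a common eigenvalue and $f(t,\psi_1)\neq f(t,\psi_2)$. With the norm topology, $\mathcal S$ is a separable metric space.

Suppose that $(t^n,\psi_1^n,\psi_2^n)\to(t,\psi_1,\psi_2)$ in $\mathcal S$ with $t^n\neq t$, and call $\lambda^n,\lambda$ the corresponding eigenvalues. Dividing \eqref{two} by $t^n-t$, we find
\[
\frac{\lambda^n-\lambda}{t^n-t}\longrightarrow f(t,\psi_i)\qquad\text{for both }i=1\text{ and }i=2,
\]
which is a contradiction. Hence the coordinate $t$ is locally constant on $\mathcal S$. By separability, it takes countably many values.

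2. Let $\mathcal S'$ be the set of pairs $(t,\psi)$ such that $\psi$ is a unit eigenvector of $A(t)$ and $f(t,\psi)\neq0$. Fix $(t_0,\psi_0)\in\mathcal S'$. Since $W'$ is continuous, \eqref{two} shows that any two points $(t,\psi)$ and $(\tilde t,\tilde\psi)$ in a small neighborhood of $(t_0,\psi_0)$ in $\mathcal S'$ satisfy
\[
|\tilde\lambda-\lambda|\geq\tfrac12|f(t_0,\psi_0)|\,|\tilde t-t| .
\]
On this neighborhood, $t$ is thus a Lipschitz function of $\lambda$, and the values of $t$ for which $\lambda\in B$ form a null set. Countably many such neighborhoods cover $\mathcal S'$. \qed

Now fix $y\in\Z^d$ and $i\leq k$. Consider the set of $\omega$ for which one of the two assertions of the theorem fails for the $i$-th component of $f_y$. The triples $(\omega,\lambda,\psi)$ with $\|\psi\|=1$ and $H_\omega\psi=\lambda\psi$ form a closed subset of $\Omega\times\R\times L^2(\R^d)$, on which $f_y$ is continuous. Our set is therefore the projection of a Borel set, so it is universally measurable.

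Freeze all the coordinates of $\omega$ except the $i$-th coordinate $t$ of $\omega_y$. Then $t$ ranges over an interval, because $K$ is convex, and by Lemma \ref{onepar} the section of our set has Lebesgue measure zero. Since $\nu$ is absolutely continuous, Fubini's theorem shows that the set is $\Pb$-null. We conclude by taking the union over $y$ and $i$. \qed

\subsubsection{Proof of Theorem \ref{small}}

Take $\omega$ such that $H_\omega\geq E_0$ and the first assertion of Theorem \ref{rigid} holds. Let $h$ be a positive solution at energy $E_0$, as in (T3). Let $\psi_1,\psi_2$ be orthonormal eigenfunctions with eigenvalue $\lambda$, and put
\[
G=\sum_{i=1}^2h^2\,\|\nabla(\psi_i/h)\|_{\R^d}^2 .
\]
By \eqref{gs}, $\int G\leq2(\lambda-E_0)$.

Fix $y$ and choose $\phi=c_1\psi_1+c_2\psi_2$ with $c_1^2+c_2^2=1$ and $\int_{\Lambda_R(y)}\phi/h=0$. The Cauchy--Schwarz inequality gives $h^2\|\nabla(\phi/h)\|_{\R^d}^2\leq G$. From Poincar\'e's inequality for $\phi/h$ and Harnack's inequality, we get
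\[
\int_{\Lambda_R(y)}\phi^2\leq\frac{C_H^2R^2}{\pi^2}\int_{\Lambda_R(y)}G .
\]
Let $w_1>0$ be a bound for the $L^\infty$ norms of the partial derivatives of $w$. Since $\phi$ is an eigenfunction with eigenvalue $\lambda$,
\[
|f_y(\psi)|=|f_y(\phi)|\leq\frac{w_1C_H^2R^2}{\pi^2}\int_{\Lambda_R(y)}G .
\]
Almost every point lies in $R^d$ of the cubes $\Lambda_R(y)$. Summing over $y$ gives the theorem with $C_*=2w_1C_H^2R^{d+2}/\pi^2$. \qed

\subsubsection{Proof of Theorem \ref{poisson}}

We assume (L), (S) and (F). In this proof, $\lambda$ and $\lambda'$ always denote eigenvalues of $H_\omega$ in $I$. The reduction to independent cubes follows the scheme of \cite{Mo,Mi,GKl14}. The first three lemmas are consequences of localization, and the fourth is our substitute for \eqref{minami}. Set
\[
M=\#\{\lambda:x_\lambda=0\},\qquad\tau_\lambda(s)=\sum_{|y-x_\lambda|\geq s}\|\chi_y\psi_\lambda\|^2 .
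\]

\begin{lem}\label{centers}
For every Borel set $B\subset I$, we have $\E\,\#\{\lambda\in B:x_\lambda=0\}=N(B)$. Moreover,
\[
\E M^2<\infty,\qquad\E\sum_{\lambda:\,x_\lambda=0}\tau_\lambda(s)=O(s^{-\infty}).
\]
\end{lem}

\proof By normalization and stationarity,
\[
\E\,\#\{\lambda\in B:x_\lambda=0\}
=\sum_y\E\sum_{\substack{\lambda\in B\\ x_\lambda=0}}\|\chi_y\psi_\lambda\|^2
=\sum_y\E\sum_{\substack{\lambda\in B\\ x_\lambda=-y}}\|\chi_0\psi_\lambda\|^2 .
\]
This equals $N(B)$, because the spectrum in $I$ is pure point and simple.

If $x_\lambda=0$, the choice $g=\one_{\{\lambda\}}$ in (L) gives
\[
\|\chi_y\psi_\lambda\|^2\leq\|\chi_0\psi_\lambda\|\,\|\chi_y\psi_\lambda\|\leq Q_y .
\]
Hence $\tau_\lambda(s)\leq\min(1,T_s)$, where $T_s=\sum_{|y|\geq s}Q_y$ and $\E T_s=O(s^{-\infty})$.

Let $s_0$ be the least positive integer with $T_{s_0}\leq1/2$. Since $\Pb(s_0>s)\leq2\,\E T_s$, all the moments of $s_0$ are finite. Each $\psi_\lambda$ centered at $0$ has at least half of its mass in the cells with $|y|<s_0$. By (T1), $M\leq Cs_0^d$, so $\E M^2<\infty$. The last expectation in the lemma is at most $\E(MT_s^{1/2})\leq(\E M^2\,\E T_s)^{1/2}$. \qed

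\begin{lem}\label{embed}
There is a constant $C_1\geq1$ with the following property. Let $L$ be odd, $z\in\Z^d$ and $s\geq R+4$. Let $J\subset I$ be a compact interval containing distinct eigenvalues $\lambda_1,\dots,\lambda_p$ such that
\[
|x_{\lambda_i}-z|\leq L/2-2s\quad(i\leq p),\qquad\sigma:=\Big(\sum_{i=1}^p\tau_{\lambda_i}(s)\Big)^{1/2}\leq\frac12 .
\]
Then $H_L(z)$ has at least $p$ eigenvalues in $J^{C_1\sigma}$.
\end{lem}

\proof The mass of $\psi_{\lambda_i}$ in $\{|x-z|\geq L/2-s+1\}$ is at most $\tau_{\lambda_i}(s)$. Take a smooth function $0\leq\theta\leq1$, equal to $1$ for $|x-z|\leq L/2-s+2$ and to $0$ for $|x-z|\geq L/2-s+3$, with derivatives bounded independently of $L$ and $s$. Its support lies in $\Lambda_{L-2R}(z)$.

Let $\psi$ be a unit vector in the span of the $\psi_{\lambda_i}$. By the Cauchy--Schwarz inequality and (T2), we have $\|(1-\theta)\psi\|\leq\sigma$ and $\|[\Delta,\theta]\psi\|\leq C\sigma$. If $c$ is the midpoint of $J$, it follows that
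\[
\|(H_L(z)-c)\theta\psi\|\leq\frac{|J|}2+C\sigma\leq\Big(\frac{|J|}2+C_1\sigma\Big)\|\theta\psi\| .
\]
In the last step we used $\|\theta\psi\|\geq1-\sigma$ and $|J|\leq|I|$. The functions $\theta\psi$ span a space of dimension $p$, so the min-max principle for $(H_L(z)-c)^2$ gives the result. \qed

The next bound is of the same type as the enhanced Wegner estimate of \cite{GKl13}.

\begin{lem}\label{mean}
Let $I_0\subset I$ be a compact interval and $m\geq1$. There is $C$ such that, for every odd $L$ and every interval $J\subset I_0$,
\[
\E\,\tr\one_J(H_L)\leq L^dN(J^\varepsilon)+C\varepsilon,\qquad\varepsilon=L^{-m}.
\]
\end{lem}

\proof By (T1), we may assume that $L$ is large. Fix $\beta\in C_c^\infty(I)$ with $0\leq\beta\leq1$ and $\beta=1$ near $I_0$, so that $\beta=1$ on $J^\varepsilon$. Take a smooth function $0\leq\theta\leq1$, equal to $1$ on $\Lambda_{L/2}$, supported in $\Lambda_{L/2+1}$, and with derivatives bounded independently of $L$.

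Let $\phi$ be a normalized eigenfunction of $H_L$ with eigenvalue $\mu\in J$. The function $v=(H_\omega-\mu)\theta\phi=-[\Delta,\theta]\phi$ has norm at most $C$ and is supported in cells with $|y|\geq L/5$. With $P=\one_{J^\varepsilon}(H_\omega)$, we have
\[
(1-P)\theta\phi=g_1(H_\omega)v+g_2(H_\omega)v,\qquad
g_1(t)=\frac{\beta(t)-\one_{J^\varepsilon}(t)}{t-\mu},\quad g_2(t)=\frac{1-\beta(t)}{t-\mu}.
\]
The function $g_1$ is supported in $I$ and bounded by $L^m$, so (L) applies to it. The function $g_2$ satisfies the hypothesis of (T4), uniformly in $\mu\in I_0$. Therefore
\[
\|\chi_0\phi-\chi_0P\theta\phi\|\leq Z_L,
\]
where the random variable $Z_L$ does not depend on $\phi$ or $J$, and $\E Z_L=O(L^{-\infty})$.

Both vectors have norm at most $1$, so their squared norms differ by at most $2Z_L$. We sum over an orthonormal basis of eigenfunctions of the range of $\one_J(H_L)$, which has at most $CL^d$ elements. Since $\phi\mapsto\theta\phi$ is a contraction, we obtain
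\[
\tr\big(\chi_0\one_J(H_L)\chi_0\big)\leq\|\chi_0P\|_2^2+CL^dZ_L .
\]
The law of $H_L$ is invariant under the integer translations of the torus, so the left side has expectation $L^{-d}\,\E\tr\one_J(H_L)$. Finally, $\E\|\chi_0P\|_2^2=N(J^\varepsilon)$. \qed

We measure the separation of an eigenvalue from the others by
\[
\gamma(\lambda)=\inf_{\lambda'\neq\lambda}|\lambda-\lambda'|\,\big(1+|x_\lambda-x_{\lambda'}|\big)^{3d+1}.
\]

\begin{lem}\label{dioph}
Almost surely, $\gamma(\lambda)>0$ for every $\lambda$.
\end{lem}

\proof For a compact interval $I_0\subset I$ and $c\geq1$, let
\[
B=\{E\in I_0:N([E-t,E+t])\leq ct\text{ for all }t\in(0,1]\}.
\]
By Lebesgue's differentiation theorem, countably many such sets cover $I$ up to a null set. By Theorem \ref{rigid} and (F), this null set almost surely contains no eigenvalue. In view of stationarity, it is enough to treat the eigenvalues $\lambda\in B$ with $x_\lambda=0$.

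For $y\in\Z^d$ with $|y|$ large, put $\varepsilon=|y|^{-3d-1}$. Let $D_y$ be the event that some $\lambda\in B$ centered at $0$ and some $\lambda'$ centered at $y$ satisfy $|\lambda-\lambda'|\leq\varepsilon$. Let $\ell$ be the largest odd integer not exceeding $|y|$. The operators $H_\ell(0)$ and $H_\ell(y)$ are independent.

Apply Lemma \ref{embed} with $p=1$ and $s=\ell/4$, together with Lemma \ref{centers} and Markov's inequality. Outside an event of probability $O(|y|^{-\infty})$, every eigenvalue centered at $z\in\{0,y\}$ is within $\varepsilon$ of the spectrum of $H_\ell(z)$. If in addition $D_y$ occurs, then $H_\ell(0)$ has an eigenvalue $\mu$ within $\varepsilon$ of a point of $B$, and $H_\ell(y)$ has an eigenvalue in $[\mu-3\varepsilon,\mu+3\varepsilon]$.

Condition on $H_\ell(0)$. There are at most $C\ell^d$ choices for $\mu$. We use Lemma \ref{mean} with $m=3d+2$, on a compact interval slightly larger than $I_0$. For each choice of $\mu$, the conditional probability is at most
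\[
\ell^dN([\mu-4\varepsilon,\mu+4\varepsilon])+C\varepsilon\leq(5c\,\ell^d+C)\,\varepsilon .
\]
Hence $\Pb(D_y)=O(|y|^{-d-1})$, and almost surely only finitely many events $D_y$ occur. For a given $\lambda\in B$ centered at $0$, all but finitely many terms in the infimum defining $\gamma(\lambda)$ are then at least $1$, because each site is the center of finitely many eigenvalues. The remaining terms are positive. \qed

\noindent\emph{Choice of the energy.} For integers $i\geq1$, define measures on $I$ by
\[
N^{(i)}(B)=\E\,\#\{\lambda\in B:x_\lambda=0,\ \gamma(\lambda)\leq1/i\}.
\]
They are bounded by $N$ and decrease with $i$. By Lemma \ref{dioph} and dominated convergence, $N^{(i)}(I)\to0$. Their densities $n^{(i)}$ therefore decrease to $0$ almost everywhere.

We fix $E\in I$ such that $n^{(i)}(E)\to0$ and such that the distribution functions of $N$ and of all the $N^{(i)}$ are differentiable at $E$, with derivatives $n(E)$ and $n^{(i)}(E)$. Almost every $E$ has these properties. If the endpoints of intervals $A_L$ converge to those of a bounded interval $A$, then
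\begin{equation}\label{leb}
L^dN(E+L^{-d}A_L)\longrightarrow n(E)|A|,
\end{equation}
and the same holds for each $N^{(i)}$.

\medskip
\noindent\emph{Independent cubes.} Let $\ell$ be the largest odd integer not exceeding $L^{1/5}$, and let $s=\sqrt\ell$. Starting from a corner of $\Lambda_L$, place in it a regular grid of $b_L=\lfloor L/\ell\rfloor^d$ disjoint cubes $\Lambda_\ell(z_j)$, with $z_j\in\Z^d$. The \emph{core} of the $j$-th cube is the set of $x\in\Z^d$ with $|x-z_j|\leq\ell/2-2s$. Together, the cores contain $(1-o(1))L^d$ sites.

Let $\eta_j(A)=\tr\one_{E+L^{-d}A}(H_\ell(z_j))$. These point processes are i.i.d. Let $X_j(A)$ be the number of $\lambda\in E+L^{-d}A$ centered in the $j$-th core.

Fix a compact interval $A=[t_1,t_2]$ and put $A^-=[t_1+L^{-d},t_2-L^{-d}]$, which may be empty. By Lemma \ref{centers} and Markov's inequality, the event
\[
\mathcal G=\Big\{C_1^2\sum_{\lambda:\,x_\lambda\in\Lambda_L}\tau_\lambda(s)\leq L^{-4d}\Big\}
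\]
satisfies $\Pb(\mathcal G^c)=O(L^{-\infty})$. Set $Y_j=X_j(A^-)\one_{\mathcal G}$. Lemma \ref{embed}, applied to each small cube and to $\Lambda_L$, gives for large $L$
\begin{equation}\label{lower}
Y_j\leq\eta_j(A),\qquad\sum_jY_j\leq\xi_{L,E}(A).
\end{equation}
Clearly, we also have $Y_j\leq X_j(A)$.

We now compare expectations. By the Cauchy--Schwarz inequality,
\[
\E\Big[\one_{\mathcal G^c}\sum_jX_j(A)\Big]\leq L^d\big(\E M^2\,\Pb(\mathcal G^c)\big)^{1/2}\longrightarrow0 .
\]
Lemma \ref{centers} and \eqref{leb} then show that $\sum_j\E Y_j$ and $\sum_j\E X_j(A)$ both tend to $n(E)|A|$. On the other hand, use Lemma \ref{mean} with $m=10d$, for the sides $L$ and $\ell$. With \eqref{leb}, it shows that the upper limits of $\E\,\xi_{L,E}(A)$ and of $\sum_j\E\,\eta_j(A)$ are at most $n(E)|A|$. In view of \eqref{lower}, we conclude that
\begin{equation}\label{close}
\sum_j\E\,|\eta_j(A)-X_j(A)|\to0,\qquad\E\Big|\xi_{L,E}(A)-\sum_j\eta_j(A)\Big|\to0 .
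\end{equation}

\medskip
\noindent\emph{Absence of double points.} If $X_j(A)\geq2$, each eigenvalue counted by $X_j(A)$ satisfies
\[
\gamma(\lambda)\leq|A|\,L^{-d}\ell^{3d+1}\leq|A|\,L^{-d/5}.
\]
For fixed $i$ and large $L$, this is less than $1/i$. Hence
\[
\limsup_{L\to\infty}\sum_j\E\big[X_j(A)\one_{X_j(A)\geq2}\big]\leq\lim_{L\to\infty}L^dN^{(i)}(E+L^{-d}A)=n^{(i)}(E)|A| .
\]
Letting $i\to\infty$, we see that the left side is zero. It follows that $\sum_j\Pb(X_j(A)\geq2)\to0$ and $\sum_j\Pb(X_j(A)\geq1)\to n(E)|A|$. By \eqref{close}, the same limits hold for the $\eta_j(A)$.

By (T5), $\sum_j\eta_j\otimes\delta_{z_j/L}$ converges to the Poisson process with intensity $n(E)\,dt\,dx$. The second relation in \eqref{close} now gives the first assertion of the theorem.

For the second assertion, let $D\subset\overline{\Lambda_1}$ be a box. The numbers $\Xi_{L,E}(A\times D)$ and $\sum_{j:\,z_j/L\in D}X_j(A)$ differ only through eigenvalues in $E+L^{-d}A$ that are centered in $\Lambda_L$, either outside the cores or within distance $\ell$ of the boundary of $LD$. There are $o(L^d)$ such sites, so the difference tends to $0$ in mean, by Lemma \ref{centers} and \eqref{leb}. The first relation in \eqref{close} completes the proof. \qed

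\subsubsection{Proof of Corollary \ref{spacing}}

We keep the notation of the previous proof and write $\eta_{j,E}$ for $\eta_j$. Set
\[
G_L(t)=\big|\{E\in I_0:\xi_{L,E}([0,t])=0\}\big|,
\]
and define $\widetilde G_L(t)$ in the same way from $\sum_j\eta_{j,E}$. By Theorem \ref{poisson}, \eqref{close} and dominated convergence,
\[
\E\,G_L(t)\to G(t):=\int_{I_0}e^{-tn(E)}\,dE,\qquad\E\,|G_L(t)-\widetilde G_L(t)|\to0 .
\]
By (T1), changing the variables in one small cube changes $\widetilde G_L(t)$ by at most $Ct\,\ell^dL^{-d}$. The Efron--Stein inequality thus bounds its variance by $Ct^2\ell^dL^{-d}$. Hence $G_L(t)\to G(t)$ in probability.

Let $(g_i)$ be the lengths of the intervals into which the eigenvalues of $H_L$ cut $I_0$. The convex function $t\mapsto\sum_i(g_i-tL^{-d})_+$ differs from $G_L(t)$ by at most $tL^{-d}$. Its right derivative is $-L^{-d}\#\{i:g_i>tL^{-d}\}$. Since $G$ is differentiable on $(0,\infty)$, convexity implies that this derivative converges in probability to $G'(t)$. The two extreme intervals change the count by at most $2$, and \eqref{sp} follows. \qed

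\subsection{Proofs of Section \ref{s5}}

\subsubsection{Proof of Proposition \ref{Prdm}}

For $a\in K$ and real $\phi\in H^1(\Lambda_1)$, set
\[
\mathcal E(a,\phi)=\int_{\Lambda_1}\Big(\|\nabla\phi\|_{\R^d}^2+\big(q(\cdot-a)-E_0\big)\phi^2\Big),\qquad
F(a,\phi)=-\int_{\Lambda_1}\nabla q(\cdot-a)\,\phi^2 .
\]
Since $e(a)\geq E_0$, we have $\mathcal E\geq0$. We claim that there is $c>0$ such that, for all $a$ and $\phi$,
\begin{equation}\label{cell}
|F(a,\phi)|+\mathcal E(a,\phi)\geq c\,\|\phi\|^2 .
\end{equation}
Otherwise, the left side tends to $0$ along a sequence $(a_n,\phi_n)$ with $\|\phi_n\|=1$. The $\phi_n$ are bounded in $H^1(\Lambda_1)$. Along a subsequence, $a_n\to a$ and $\phi_n\to\phi$ weakly in $H^1$ and strongly in $L^2$. Then $\|\phi\|=1$, $\mathcal E(a,\phi)=0$ and $F(a,\phi)=0$. So $e(a)=E_0$ and $\phi$ is the Neumann ground state. The Feynman--Hellmann formula gives $\nabla e(a)=F(a,\phi)=0$, which contradicts Proposition \ref{known}.

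Let $\psi$ be an eigenfunction with eigenvalue $\lambda$. On the cell $\Lambda_1(y)$, the potential equals $q(\cdot-y-\omega_y)$. Apply \eqref{cell} to $a=\omega_y$ and $\phi=\psi(\cdot+y)$, and sum over $y$:
\[
\sum_y|f_y(\psi)|+(\lambda-E_0)\geq c .
\]
Thus (P) holds with $\kappa=\delta_0=c/2$. \qed

\subsubsection{Proof of Proposition \ref{Palloy}}

Put $\bar a=(a_++a_-)/2$ and $b=(a_+-a_-)/2>0$. Let $\bar H$ be the periodic operator obtained by setting every $\omega_y$ equal to $\bar a$. Let $\bar E$ be the bottom of its spectrum and $\bar\varphi>0$ its periodic ground state. We first show that $E_0<\bar E$.

For a periodic sequence of signs $(\epsilon_y)$, let $U=\sum_y\epsilon_yu(\cdot-y)$. Two sequences that differ exactly on $(R+1)\Z^d$ cannot both give $U=0$, because $u\neq0$. So we may choose one with $U\neq0$. After a global change of sign, the integral of $U\bar\varphi^2$ over a period is non-positive.

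On the corresponding torus, the Rayleigh quotient of $\bar\varphi$ for $\bar H+bU$ is then at most $\bar E$. If the lowest eigenvalue were not smaller than $\bar E$, then $\bar\varphi$ would be an eigenfunction with eigenvalue $\bar E$, forcing $U\bar\varphi=0$. So this eigenvalue is smaller than $\bar E$. It belongs to $\Sigma$, because the configuration $(\bar a+b\epsilon_y)$ lies in the support of $\Pb$. Hence $E_0<\bar E$.

We finish with the homogeneity argument of \cite{K95}. For an eigenfunction $\psi$ with eigenvalue $\lambda$,
\[
\sum_y(\omega_y-\bar a)f_y(\psi)=\lambda-\langle\psi,\bar H\psi\rangle\leq\lambda-\bar E .
\]
Therefore $b\sum_y|f_y(\psi)|\geq\bar E-\lambda$, and (P) holds with $\delta_0=(\bar E-E_0)/2$ and $\kappa=\delta_0/b$. \qed

\subsection{Proofs of Section \ref{s6}}

\subsubsection{Proof of Theorem \ref{weak}}

Choose $R$ so that $\Lambda_R$ contains the support of $q(\cdot-\varepsilon a)$ for all $a\in K$ and $0\leq\varepsilon\leq1$. Let $\bar H=-\Delta+\bar V$ be the operator with $\varepsilon=0$, and let $\bar E$ be the bottom of its spectrum. There is $c>0$ such that, for every real $\phi\in H^1(\Lambda_R)$,
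\[
\Big|\int_{\Lambda_R}\phi^2\nabla q\Big|+\int_{\Lambda_R}\varphi^2\,\|\nabla(\phi/\varphi)\|_{\R^d}^2\geq c\int_{\Lambda_R}\phi^2 .
\]
Otherwise, the compactness argument used for \eqref{cell} would produce a non-zero multiple $\phi$ of $\varphi$ with $\int\phi^2\nabla q=0$, contrary to the hypothesis.

Let $\psi$ be an eigenfunction of $H_\omega$ with eigenvalue $\lambda$, and put $\bar f_y=\int\psi^2\nabla q(\cdot-y)$. Apply the last inequality to $\psi(\cdot+y)$, sum over $y$, and use \eqref{gs} with $h=\varphi$:
\[
\sum_y|\bar f_y|+R^d\langle\psi,(\bar H-\bar E)\psi\rangle\geq cR^d .
\]
In what follows, $o(1)$ refers to $\varepsilon\to0$ and is uniform in $\omega$ and $\psi$. We have $\|V_\omega-\bar V\|_\infty=o(1)$, hence $E_0=\bar E+o(1)$ and
\[
\langle\psi,(\bar H-\bar E)\psi\rangle\leq\lambda-E_0+o(1).
\]
The uniform continuity of $\nabla q$ gives $\sum_y|\varepsilon^{-1}f_y(\psi)+\bar f_y|=o(1)$. Altogether,
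\[
\sum_y|f_y(\psi)|\geq\varepsilon R^d\big(c-(\lambda-E_0)-o(1)\big).
\]
For small $\varepsilon$, this is (P) with $\delta_0=c/2$ and $\kappa=\varepsilon cR^d/4$. \qed

\end{document}
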